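\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcounter{intro}
\newtheorem{introthm}[intro]{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[Wave equations on contact and fat manifolds]
{On $L^p$ estimates for wave equations on contact and fat sub-Riemannian manifolds}
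\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $L$ be a sub-Laplacian on a closed contact manifold of dimension $d$, or more generally on a fat sub-Riemannian manifold with bounded geometry. We prove that $(1+t^2L)^{-s/2}\cos(t\sqrt L)$ is bounded on $L^p$, $1<p<\infty$, locally uniformly in $t$, for the optimal exponent $s=(d-1)|1/p-1/2|$. This extends the theorem of Seeger, Sogge and Stein to these non elliptic operators and answers two questions of Martini and M\"uller. The propagator is constructed along the Hamiltonian flow of the principal symbol, as in the work of Lescure and Vassout for elliptic operators on Lie groupoids.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article determines the loss of $L^p$ regularity in the Cauchy problem
\begin{equation}\label{intro:wave}
\begin{cases}
(\dfrac{\partial^2}{\partial t^2}+L)u=0\\
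u(0)=u_0,\quad \partial_tu(0)=u_1
\end{cases}
\end{equation}
when $L$ is the sub-Laplacian of a contact or, more generally, of a fat distribution. Thus $M$ is a manifold of dimension $d$ with a smooth positive density, $E\subsetneq TM$ is a subbundle with a metric, and $L=\sum X_j^*X_j$ in any local orthonormal frame of $E$. The subbundle is \emph{fat} if the form $(X,Y)\mapsto\langle\xi,[X,Y]\rangle$ is non degenerate on $E$ for every nonzero $\xi\in E^\perp$. Contact distributions are the fat ones of corank one, and the two step Carnot groups whose first layer is fat are the M\'etivier groups. We set
$$ s_p=(d-1)\Big|\frac1p-\frac12\Big|. $$

For an elliptic operator, the solution of \eqref{intro:wave} loses $s_p$ derivatives in $L^p$, $1<p<\infty$. This is due to Miyachi and Peral on $\RR^d$ \cite{Mi,Pe}, and to Seeger, Sogge and Stein on closed manifolds \cite{SSS}. For sub-Laplacians, derivatives are counted with powers of $\sqrt L$. M\"uller and Stein obtained every loss $s>s_p$ on the Heisenberg groups \cite{MSt}, and M\"uller and Seeger reached $s=s_p$ on groups of Heisenberg type \cite{MSe}. Martini and M\"uller then obtained $s>s_p$ on all M\'etivier groups \cite{MM}. In the other direction, Martini, M\"uller and Nicolussi Golo proved that no sub-Laplacian does better than $s_p$ \cite{MMN}.

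All these upper bounds concern invariant operators on groups. Two questions are raised in \cite[Section 1.1]{MM}. The first is the case of operators without symmetry, such as small perturbations of the Heisenberg sub-Laplacian or sub-Laplacians on compact Heisenberg manifolds. The second is the endpoint $s=s_p$, which is left open there even for the non isotropic Heisenberg groups. Both are contained in the following problem:

\bigskip $(\cP)$ \emph{Does the estimate of Seeger, Sogge and Stein hold, with the same exponent $s_p$, for the sub-Laplacian of an arbitrary metric on a contact or fat distribution?}

\bigskip The answer is yes. The bounded geometry assumption below is defined in Section \ref{sec:notation}. It holds on closed manifolds and on M\'etivier groups.

\begin{introthm}\label{intro:main}
Let $M$ be a fat sub-Riemannian manifold with bounded geometry. For $1<p<\infty$ and $T>0$, the operators
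$$ (1+t^2L)^{-s_p/2}\cos(t\sqrt L)\qquad\text{and}\qquad (1+t^2L)^{(1-s_p)/2}\,\frac{\sin(t\sqrt L)}{t\sqrt L} $$
are bounded on $L^p(M)$, uniformly for $0<t\le T$.
\end{introthm}

In the two main cases we also treat the half wave group and the exponent $p=1$.

\begin{introthm}\label{intro:half}
Let $M$ be a closed fat sub-Riemannian manifold or a M\'etivier group. For $1<p<\infty$, $\chi\in C_c^\infty(]0,\infty[)$, $\lambda\ge1$ and $0<t\le T$, we have
$$ \big\|(1+t^2L)^{-s_p/2}e^{\pm it\sqrt L}\big\|_{p\to p}\le C,\qquad \big\|\chi(t\sqrt L/\lambda)e^{\pm it\sqrt L}\big\|_{1\to1}\le C\lambda^{(d-1)/2}, $$
with $C$ independent of $t$ and $\lambda$. On a M\'etivier group one may take $T=\infty$.
\end{introthm}

These exponents are optimal. Indeed, by \cite[Theorem 1.1(ii)]{MMN}, if $\chi\ne0$ and $\|\chi(t\sqrt L/\lambda)\cos(t\sqrt L)\|_{p\to p}\le C\lambda^s$ for all small $t$ and large $\lambda$, then $s\ge s_p$.

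We now describe the proof. Its scheme resembles that of the work of Lescure and Vassout \cite{LV} on $e^{-itP}$ for an elliptic operator $P$ on a Lie groupoid, which extends H\"ormander's construction on manifolds. The initial Lagrangian is moved by the Hamiltonian flow of the principal symbol, transport equations are solved along it for all times, and Duhamel's formula compares the result with the exact unitary group. This is done at once on all the fibers of the groupoid. A similar uniformity matters here: the rescalings of $M$ form the fibers of its tangent groupoid \cite{vEY}, and an estimate at time $1$ on all of them is an estimate at all small times on $M$.

The obstacle is the lack of ellipticity. The principal symbol $\sigma$ of $L$ vanishes on the cone $E^\perp$. At a unit covector at distance $\eps$ from this cone, the geodesic spirals about $1/\eps$ times in unit time, and the time one flow of $\sqrt\sigma$ has a differential of size $1/\eps$. The flow $\Phi_\tau$ of $\sigma$ runs over the same arc in a time $\tau\simeq1/\eps$, and it behaves much better.

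\begin{introthm}\label{intro:flow}
At the unit covectors lying at distance $O(\eps)$ from $E^\perp$, the map $\Phi_\tau$ moves points by $O(\eps)$ and has a bounded differential for $|\tau|=O(1/\eps)$, uniformly as $\eps\to0$.
\end{introthm}

This elementary fact is proved in Section \ref{sec:flow}. It allows us, in Section \ref{sec:packets}, to solve the transport equations for ordinary isotropic wave packets during these long times. We use there the expansion of Hagedorn and of Combescure and Robert \cite{Hag,CR}. The use of wave packets to describe Fourier integral operators goes back to \cite{CF}.

The passage from $e^{-isL}$ to $e^{-i\sqrt L}$ is made by the subordination formula of \cite{MSe}, recalled in Section \ref{sec:functions}. It flattens each packet into a plate, and the $L^1$ norm of the kernel is obtained in Section \ref{sec:L1} by counting plates. As in \cite{MM}, the frequencies closest to $E^\perp$ are treated apart, using only the fact that they move slowly. The endpoint is reached in Section \ref{sec:sum} by means of the angular decomposition of \cite{SSS}, used on the side of the data as in \cite{Sm}. For the related question of the propagation of singularities, see \cite{Mel}.

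Much of the argument only uses that the characteristic cone is symplectic. It therefore gives a result for operators of non constant rank, for which we do not reach the endpoint.

\begin{introthm}\label{intro:grushin}
Let $L$ be either the Grushin operator $-\partial_x^2-x^2\partial_u^2$ on $\RR^2$, or an operator on a closed manifold which is locally of the form $\sum X_j^*X_j$, where the real vector fields $X_j$ may be dependent and the matrix $(\langle\xi,[X_i,X_j]\rangle)$ is invertible at every $\xi\neq0$ annihilating all of them. Then $(1+L)^{-s/2}e^{it\sqrt L}$ is bounded on $L^p$ for $1\le p\le\infty$, $s>s_p$ and $t\in\RR$.
\end{introthm}

For the Grushin operator, this was proved by Meyer \cite{Mey} for data supported in a strip $|x|\le C$.

Theorem \ref{intro:main} covers in particular the following cases, to which we return in the last section:
\begin{enumerate}
\item closed contact manifolds with an arbitrary metric, and their coverings;
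\item closed fat manifolds of higher corank, such as quaternionic contact manifolds;
\item M\'etivier groups;
\item source fibers of a Lie groupoid with compact base, for a fat subbundle of its Lie algebroid.
\end{enumerate}
Apart from manifolds locally isometric to a M\'etivier group, we know of no earlier proof in cases (1), (2) and (4), even for $s>s_p$.

\section{Notation and background}\label{sec:notation}

\noindent\textbf{Fat structures.} We denote by $k$ the rank of $E$ and by $m=d-k$ its corank, and we set
$$ Q=k+2m,\qquad \gamma=\frac{d-1}2. $$
Given a local orthonormal frame $X_1,\dots,X_k$, we write
$$ \sigma_j(x,\xi)=\langle\xi,X_j(x)\rangle,\qquad \sigma=\sum_j\sigma_j^2,\qquad J_{ij}=H_{\sigma_j}\sigma_i=\langle\xi,[X_j,X_i]\rangle, $$
where $H_f=\partial_\xi f\cdot\partial_x-\partial_xf\cdot\partial_\xi$. The matrix $J$ is skew symmetric, and fatness means that it is invertible on $E^\perp\setminus0$. In that case, for $0\ne X\in E_x$, the map $Y\mapsto[X,Y]$ from $E_x$ to $T_xM/E_x$ is onto and kills $X$. Hence
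\begin{equation}\label{eq:mk}
1\le m\le k-1 .
\end{equation}

\medskip\noindent\textbf{Bounded geometry.} Let $\BB_a\subset\RR^d$ be the open ball of center $0$ and radius $a$. We say that $M$ has bounded geometry if every point is the center of a chart with range $\BB_1$, carrying an orthonormal frame $(X_j)$, in such a way that, uniformly over these charts:
\begin{enumerate}
\item[(B1)] the transition maps, the coefficients of the $X_j$ and the logarithm of the density are bounded, as well as each of their derivatives;
\item[(B2)] $|X_1\wedge\dots\wedge X_k|\ge c>0$;
\item[(B3)] $\sigma(x,\xi)+|\det J(x,\xi)|\ge c>0$ for $|\xi|=1$.
\end{enumerate}
Given the first two conditions, (B3) amounts to a lower bound for $|\det J|$ on the unit covectors of $E^\perp$. The word chart always refers to one of these charts, and we may assume $M$ connected.

We write $A\lesssim B$ for $A\le CB$, $A\simeq B$ for $A\lesssim B\lesssim A$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. \emph{All constants depend on $M$ only through the bounds in} (B1)--(B3). Condition (B2) gives, for the Lebesgue measure,
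\begin{equation}\label{eq:vol}
\operatorname{Leb}\{\xi\ ;\ |\xi|\le S,\ \sigma(y,\xi)\le R^2\}\lesssim R^kS^m .
\end{equation}

\medskip\noindent\textbf{Balls and subelliptic estimates.} Let $B(y,r)$ be the closed Carnot--Carath\'eodory ball and $|B(y,r)|$ its measure. We use three classical facts.
\begin{enumerate}[(a)]
\item There is $r_0\in\,]0,1]$ such that, for $r\le r_0$, we have $|B(y,r)|\simeq r^Q$ and, in the chart centered at $y$,
\begin{equation}\label{eq:box}
B(y,r)\subset\{x\in\BB_{1/8}\ ;\ |x|\le Cr,\ \operatorname{dist}(x,E_y)\le Cr^2\}.
\end{equation}
See \cite{NSW}, and \cite{Str} for the uniformity of the constants. Since the distance is a length distance, it follows that $|B(y,R)|\le Ce^{CR}$. It also follows that $B(y,1)$ is a space of homogeneous type whose balls of radius $r\le1$ have measure $\simeq r^Q$.
\item The $X_j$ and their first brackets span $TM$ uniformly, so that $L$ is subelliptic with a gain of one derivative \cite{Ko,RS}. By iteration, for $\varphi\in C_c^\infty(\BB_1)$ and any integer $N\geq0$,
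\begin{equation}\label{eq:subell}
\|\varphi u\|_{H^N(\RR^d)}\le C_N\|(1+L)^Nu\|_{L^2(M)} .
\end{equation}
The commutator proof of \cite{Ko} only involves finitely many of the bounds above for each $N$.
\item The manifold $M$ is complete. Hence $L$ is essentially self adjoint, and $\cos(t\sqrt L)$ enlarges supports by at most $|t|$ \cite{CM}. So if $F$ is even and $\supp\hat F\subset[-R,R]$, then $F(\sqrt L)$ enlarges supports by at most $R$.
\end{enumerate}

\medskip\noindent\textbf{Rescaling.} Let $M_t$ be the manifold $M$ with its metric multiplied by $t^{-2}$ and its density by $t^{-Q}$. Its sub-Laplacian is $t^2L$.

\begin{lem}\label{lem:rescale}
The manifolds $M_t$, $0<t\le T$, have bounded geometry with bounds independent of $t$.
\end{lem}
\begin{proof}
Only small $t$ has to be considered. Rotate the chart centered at $y$ so that $E_y=\RR^k\times0$, and pull it back by $\Delta_t(x',x'')=(tx',t^2x'')$. If $X_j$ has coefficients $(a',a'')$, then $tX_j$ now has coefficients $(a'\circ\Delta_t,\,t^{-1}a''\circ\Delta_t)$. They are bounded in $C^\infty$ because $a''(0)=0$. The bounds on the density and (B2) are clear.

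A unit covector $(\xi',\xi'')\in E^\perp$ of the new chart has $|\xi''|\simeq1$, so its norm in the old chart is $\simeq t^{-2}$. The brackets are multiplied by $t^2$, and (B3) follows.

Finally, let $\kappa$ be a transition map between new charts. Two overlapping frames differ by a matrix which is bounded in $C^\infty$. So the fields $tX_j$, $t^2[X_i,X_j]$ of the first chart have coefficient matrices $A_1$, $A_2$ that are bounded in $C^\infty$ in both charts, and $A_1$ is uniformly surjective. The identity $d\kappa\,A_1=A_2\circ\kappa$ then bounds all derivatives of $\kappa$ by induction.
\end{proof}

\noindent\textbf{Half densities.} In a chart, we multiply functions by the square root of the density and use the Lebesgue measure. This preserves $L^2$ norms and changes $L^1$ norms by bounded factors. The operator $L$ becomes real and symmetric for the Lebesgue measure. Its Weyl symbol is therefore $\sigma(x,\xi)+V(x)$, with $V$ bounded in $C^\infty$.

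\section{Functions of $\sqrt L$ and the one parameter group $e^{-isL}$}\label{sec:functions}

The first lemma is the argument of Cheeger, Gromov and Taylor \cite{CGT}.

\begin{lem}\label{lem:cgt}
Let $F\in\cS(\RR)$ be even.
\begin{enumerate}
\item There is $N$ such that, for all $y\in M$,
$$\|F(\sqrt L)\delta_y\|_1\lesssim\sum_{j\ge0}|B(y,j+1)|^{1/2}\,\|\hat F\|_{C^N([j-1,j+1])}.$$
\item If $\supp\hat F\subset[-1,1]$, then $F(\sqrt L/\lambda)$ is bounded on $L^1$ uniformly in $\lambda\ge1$. If moreover $f$ is supported in a ball of radius $r$ and $\int f=0$, then $\|F(\sqrt L/\lambda)f\|_1\lesssim\lambda r\|f\|_1$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:subell} and duality, $(1+L)^{-d}$ maps $\delta_y$ and its first derivatives into a bounded subset of $L^2$. For (1), cut $\hat F$ into even pieces supported in $j-1\le|t|\le j+1$, and use (c) and the Cauchy--Schwarz inequality.

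The same remark shows that the kernel of $F(\sqrt L)$ and its first derivatives are bounded. Apply this on $M_{1/\lambda}$. The kernel of $F(\sqrt L/\lambda)$ is then $O(\lambda^Q)$, and its horizontal gradient is $O(\lambda^{Q+1})$. Under the assumption of (2) it vanishes at distances larger than $1/\lambda$, and both assertions follow.
\end{proof}

From now on, $\chi$ ranges in a bounded set of smooth functions supported in $[1/2,2]$. For $\lambda\ge1$ we set
$$ W=\chi(\sqrt L/\lambda)e^{-i\sqrt L},\qquad I=[1/2,8]. $$
Since $L$ is real, estimates for $W$ also hold with $e^{i\sqrt L}$ in place of $e^{-i\sqrt L}$. The next formula is taken from \cite{MSe}.

\begin{lem}\label{lem:subord}
There is a bounded family $a_\lambda\in C_c^\infty(I)$ such that, in operator norm on $L^2$ and for every $N$,
\begin{equation}\label{eq:subord}
W=\lambda^{1/2}\int_I a_\lambda(\rho)\,e^{-i\lambda\rho/4}\,e^{-iL/(\lambda\rho)}\,d\rho+O(\lambda^{-N}).
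\end{equation}
\end{lem}
\begin{proof}
By Fourier inversion, $\chi(\sqrt x)e^{-i\lambda\sqrt x}=\frac\lambda{2\pi}\int G(s)e^{-i\lambda sx}ds$ for $x\geq0$, where
$$ G(s)=\int 2r\chi(r)e^{i\lambda(sr^2-r)}dr. $$
Outside a neighborhood of $[1/4,1]$, integration by parts gives $G(s)=O(\lambda^{-N}\langle s\rangle^{-N})$. On $[1/8,2]$, write $sr^2-r=s(r-\frac1{2s})^2-\frac1{4s}$. By stationary phase, $\lambda^{1/2}e^{i\lambda/(4s)}G(s)$ is bounded in $C^\infty$ there. It remains to insert a cutoff and to set $\rho=1/s$ and $x=L/\lambda^2$.
\end{proof}

\section{The Hamiltonian flow near the characteristic cone}\label{sec:flow}

Recall that $\Phi_\tau$ is the flow of $H_\sigma$. We consider a point $z=(y,\eta)$ in a chart, a number $0<\eps\lesssim1$ and a time $\tau$ such that
\begin{equation}\label{eq:regime}
y\in\BB_{1/2},\qquad |\eta|\simeq1,\qquad \sigma(z)^{1/2}\lesssim\eps,\qquad |\tau|\lesssim1/\eps .
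\end{equation}
Here is the precise form of Theorem \ref{intro:flow}.

\begin{prop}\label{prop:flow}
There are $\eps_0>0$ and $C$, depending on the constants in \eqref{eq:regime}, such that for $\eps\le\eps_0$ the trajectory stays over $\BB_{3/4}$ and
$$ |\Phi_\tau(z)-z|\le C\eps,\qquad \|d\Phi_\tau(z)^{\pm1}\|\le C. $$
\end{prop}
\begin{proof}
Let $\vec\sigma$ be the column vector of the $\sigma_j$. Let $\sD=d\vec\sigma$ and let $\sH$ be the matrix with columns $H_{\sigma_j}$, so that $\sD\sH=J$. Along $z(\tau)=\Phi_\tau(z)$ we have
$$ \dot z=2\sH\vec\sigma,\qquad \frac{d}{d\tau}\vec\sigma=2J\vec\sigma,\qquad |\vec\sigma|=\sigma(z)^{1/2}\lesssim\eps. $$
Suppose $z(\tau)$ stays in a small fixed neighborhood of $z$. Then (B3) shows that $J^{-1}$ is bounded along the trajectory if $\eps_0$ is small. So $\dot z=\sH J^{-1}\frac{d}{d\tau}\vec\sigma$. We integrate by parts, as one does to find the guiding center of a charged particle:
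$$ z(\tau)-z=\Big[\sH J^{-1}\vec\sigma\Big]_0^\tau-\int_0^\tau\frac{d}{ds}\big(\sH J^{-1}\big)\,\vec\sigma\,ds=O(\eps+|\tau|\eps^2)=O(\eps). $$
By continuity, the trajectory never leaves that neighborhood, and the first estimate holds.

The linearized equation has the matrix
$$ 2\sH\sD+2\sum_j\sigma_j\,dH_{\sigma_j}=A+O(\eps),\qquad A=2\sH(z)\sD(z). $$
With all matrices evaluated at $z$, we have $A^n=2^n\sH J^{n-1}\sD$ for $n\ge1$. Therefore
$$ e^{\tau A}=\Id+\sH J^{-1}(e^{2\tau J}-\Id)\sD. $$
This is bounded for all $\tau\in\RR$, because $J$ is skew symmetric. Duhamel's formula and Gronwall's lemma give $\|d\Phi_\tau(z)\|\le Ce^{C\eps|\tau|}\lesssim1$. The inverse is bounded too, since the matrix is symplectic.
\end{proof}

\section{Approximation of $e^{-isL}$ on wave packets}\label{sec:packets}

Let $\omega\ge1$ be a frequency. For $\rho\in I$ we set
$$ \hbar=\frac1{\rho\omega},\qquad P=\hbar^2L. $$
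A \emph{packet} centered at $z=(y,\eta)$, where $y\in\BB_{3/4}$ and $|\eta|\lesssim1$, is a function supported in the ball $\BB_{7/8}$ of a chart and of the form
$$ T_zb(x)=\hbar^{-d/4}e^{i\eta\cdot(x-y)/\hbar}\,b\big(\hbar^{-1/2}(x-y),\rho\big). $$
Here the \emph{profile} $b(w,\rho)$ lies in a bounded subset of $C^\infty(I,\cS(\RR^d))$, and the center does not depend on $\rho$. Constants may depend on that bounded subset. When $\rho$ is frozen at $1$, we only ask for bounds in $\cS(\RR^d)$.

Multiplication by a smooth cutoff preserves packets. So do changes of charts, once the packet has been cut off to a small fixed neighborhood of $y$, which costs $O(\hbar^\infty)$ in $L^2$. Indeed, let $x=\kappa(x')$, $y=\kappa(y')$, and write
$$\kappa(y'+\hbar^{1/2}w)=y+\hbar^{1/2}r_1(w)=y+\hbar^{1/2}d\kappa(y')w+\hbar\, r_2(w).$$
The new center is $(y',{}^td\kappa(y')\eta)$. The new profile is $e^{i\eta\cdot r_2}\,b(r_1,\rho)$, times a smooth function of $y'+\hbar^{1/2}w$. On its support $|r_1|\simeq|w|$, and the derivatives of $r_1,r_2$ in $w$ and $\rho$ grow at most polynomially.

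\begin{lem}\label{lem:spec}
Let $v$ be a packet centered at $z$. For every $a>0$ and $N$,
$$ \big\|\mathbf 1_{\{|\sqrt P-\sigma(z)^{1/2}|\ge a\}}\,v\big\|_2\le C_N(\hbar^{1/2}/a)^N . $$
\end{lem}
\begin{proof}
We may assume $a\ge\hbar^{1/2}$. In the chart, $P=\sum A_j^*A_j$, where $A_j$ and $A_j^*$ both have the form $-i\hbar X_j+\hbar c(x)$. Conjugated by $T_z$, each of them becomes $\sigma_j(z)+\hbar^{1/2}A'$, where $A'$ preserves supports and bounded sets of profiles. Hence
$$ \|(P-\sigma(z))^Nv\|_2\le C_N\,\hbar^{N/2}\big(\sigma(z)^{1/2}+\hbar^{1/2}\big)^N. $$
On the spectral set considered, $|P-\sigma(z)|\ge a\max(a,\sigma(z)^{1/2})$.
\end{proof}

\begin{prop}\label{prop:packet}
Assume \eqref{eq:regime}, with $\omega^{-1/2}\lesssim\eps\lesssim1$ and $\tau\ge0$ independent of $\rho$. Let $v$ be a packet centered at $z$. For every $N$, there is a packet $v'$ centered at $\Phi_\tau(z)=(y',\eta')$ such that, uniformly in $\rho$,
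$$ \big\|e^{-i\tau P/\hbar}v-e^{i\tau\sigma(z)/\hbar}v'\big\|_2\le C_N(\hbar^{1/2}/\eps)^N . $$
The bounds on the profile of $v'$ are independent of $\omega$, $\eps$, $z$ and $\tau$, and $|\eta'|\simeq1$. If $\eps\le\eps_0$, then $v'$ lives in the same chart as $v$.
\end{prop}
\begin{proof}
Assume first $\eps\le\eps_0$. Let $z(s)=(y(s),\eta(s))=\Phi_s(z)$ for $0\le s\le\tau$. We look for a solution of the form $u=e^{is\sigma(z)/\hbar}T_{z(s)}b(s)$. With $D_w=-i\partial_w$, we have
$$ i\hbar\partial_su=e^{is\sigma(z)/\hbar}\,T_{z(s)}\Big(\eta\cdot\dot y-\sigma(z)+\hbar^{1/2}(\dot y\cdot D_w-\dot\eta\cdot w)+i\hbar\partial_s\Big)b. $$
On the other hand, $T_{z(s)}^{-1}PT_{z(s)}$ is the differential operator with Weyl symbol
$$\sigma\big(z(s)+\hbar^{1/2}(w,\zeta)\big)+\hbar^2V\big(y(s)+\hbar^{1/2}w\big).$$
Expand it in powers of $\hbar^{1/2}$. By Hamilton's equations and Euler's identity $\eta\cdot\dot y=2\sigma$, the terms of order $1$ and $\hbar^{1/2}$ agree with those found above. The equation $i\hbar\partial_su=Pu$ thus becomes
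$$ i\partial_sb=\sum_{j=0}^N\hbar^{j/2}R_j(s)b+\hbar^{(N+1)/2}R'b. $$
The $R_j(s)$ are differential operators with polynomial coefficients, bounded in $s$ and independent of $\hbar$. The operator $R'$ has order two, and its coefficients are $O(\langle w\rangle^{N+3})$ over the chart.

The Weyl symbol of $R_0(s)$ is the quadratic form $\frac12\sigma''(z(s))$. Its propagator $\cM(s,s')$ is therefore a metaplectic operator over $d\Phi_s(z)d\Phi_{s'}(z)^{-1}$: it is unitary, and it conjugates $(w,D_w)$ by this matrix. By Proposition \ref{prop:flow}, the operators $\cM(s,s')$ are uniformly continuous on $\cS(\RR^d)$.

Let $b^0$ be the profile of $v$. The transport equations are solved by
$$ b_0(s)=\cM(s,0)b^0,\qquad b_j(s)=-i\sum_{l=1}^j\int_0^s\cM(s,s')R_l(s')b_{j-l}(s')\,ds'. $$
These operations do not depend on $\rho$. By induction, $b_j(s)=O(\langle s\rangle^j)$ in $C^\infty(I,\cS)$. Since $\hbar^{1/2}\langle s\rangle\lesssim\hbar^{1/2}/\eps\lesssim1$, the sum $b=\sum_{j\le N}\hbar^{j/2}b_j$ is a bounded profile.

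Multiply $u$ by a cutoff supported in $\BB_{7/8}$ and equal to $1$ near $\overline{\BB}_{3/4}$. The result is a function on $M$, which equals $v+O(\hbar^\infty)$ at $s=0$ and satisfies
$$ \|(i\partial_s-P/\hbar)u\|_2\lesssim\hbar^{(N+1)/2}\langle s\rangle^N. $$
Duhamel's formula for the unitary group $e^{-isP/\hbar}$ bounds the error at time $\tau$ by $C_N(\hbar^{1/2}/\eps)^{N+1}$.

If $\eps>\eps_0$, then $\tau$ is bounded. Also $|\dot y|\lesssim1$ and $|\dot\eta|\lesssim|\eta|$, because $\sigma$ is conserved. Cut $[0,\tau]$ into a bounded number of intervals, on each of which the trajectory stays over $\BB_{3/4}$ in the chart centered at its starting point. There $d\Phi$ is bounded by Gronwall's lemma. So the same construction applies on each interval, with a change of charts in between.
\end{proof}

For longer times we keep no control of the profile, but we can still locate the solution. This is done by iterating the proposition and using the conservation of energy at each step.

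\begin{cor}\label{cor:slow}
Let $\rho=1$ and $\eps\ge\hbar^{1/2}$, and let $K\ge1$ be an integer such that $K\eps$ is small enough. Let $v$ be a packet centered at $z_0=(y,\eta)$, with $y\in\BB_{1/3}$, $|\eta|\simeq1$ and $\sigma(z_0)\le\eps^2$. For $0\le\tau\le K/\eps$, the $L^2$ norm of $e^{-i\tau P/\hbar}v$ outside the Euclidean ball of center $y$ and radius $CK\eps$ is at most $C_NK\hbar^{-d}(\hbar^{1/2}/\eps)^N$, for every $N$.
\end{cor}
\begin{proof}
In this proof, small means $O(\hbar^{-d}(\hbar^{1/2}/\eps)^N)$ in $L^2$ for every $N$. Fix $g\in C_c^\infty(\BB_1)$ with $\|g\|_2=1$, and set $g_z=T_zg$. For a Borel set $Z\subset\RR^{2d}$, let
$$ \Pi_Zu=(2\pi\hbar)^{-d}\int_Z\langle u,g_z\rangle\,g_z\,dz. $$
Plancherel's formula gives $\Pi_{\RR^{2d}}=\Id$ on $L^2(\RR^d)$. If $Z$ lies over $\BB_{1/2}$, then $\Pi_Z$ acts on $L^2(M)$ through the chart, and $0\le\Pi_Z\le\Id$. A packet $v'$ centered at $z'$ satisfies $|\langle v',g_z\rangle|\le C_N\langle\hbar^{-1/2}(z-z')\rangle^{-N}$. Hence $(\Id-\Pi_Z)v'$ is small when $Z$ contains the ball of center $z'$ and radius $\eps$.

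Let $U=e^{-i\tau P/(K\hbar)}$ and $u_j=U^jv$. Let $Z_j\subset\RR^{2d}$ be the ball of center $z_0$ and radius $C_1(j+1)\eps$, and let $Z_j'=Z_j\cap\{\sigma\le9\eps^2\}$. We make two observations.
\begin{enumerate}[-]
\item By Lemma \ref{lem:spec}, up to errors $O((\hbar^{1/2}/\eps)^N)$, the function $u_j$ has its spectrum in $\{\sqrt P\le2\eps\}$, while $g_z$ has its spectrum in $\{\sqrt P>2\eps\}$ for $z\in Z_j\setminus Z'_j$. So $(\Pi_{Z_j}-\Pi_{Z'_j})u_j$ is small.
\item For $z\in Z'_j$, Propositions \ref{prop:flow} and \ref{prop:packet} approximate $Ug_z$ by a packet centered within $C\eps$ of $z$. If $C_1\ge C+1$, it follows that $(\Id-\Pi_{Z_{j+1}})U\Pi_{Z'_j}u_j$ is small.
\end{enumerate}
Since $U$ and $\Id-\Pi_{Z_{j+1}}$ are contractions, $\|(\Id-\Pi_{Z_{j+1}})u_{j+1}\|_2$ exceeds $\|(\Id-\Pi_{Z_j})u_j\|_2$ by at most a small quantity. The latter norm is small for $j=0$. Finally, $\Pi_{Z_K}u_K$ is supported within $O(K\eps)$ of $y$.
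\end{proof}

\section{The $L^1$ norm of the propagator at a given frequency}\label{sec:L1}

Our errors are measured in $L^2$, so it is convenient to use the norm of $L^1+L^2$:
$$ \|u\|_*=\inf\{\|u'\|_1+\|u''\|_2\ ;\ u=u'+u''\}. $$
It controls the $L^1$ norm on sets of bounded measure. A function is called \emph{negligible} if its $L^2$ norm is $O(\lambda^{-N})$, where $N$ can be taken as large as we wish.

We fix a chart, a cutoff $\varphi\in C_c^\infty(\BB_{1/4})$ equal to $1$ on $\BB_{1/8}$, and a number $0<\delta\le1/(10d)$. Until Theorem \ref{thm:L1}, we assume that $\lambda$ is large.

A \emph{symbol at frequency $\omega$} is a function $q(\xi)$ supported in $|\xi|\le4\omega$ and such that
$$ |\partial_\xi^\alpha(\xi\cdot\partial_\xi)^jq|\le C_{\alpha,j}\,\omega^{-|\alpha|/2}. $$
This class is stable under multiplication by $\psi(\sigma(y,\xi)/R^2)$, for $\psi\in C_c^\infty(\RR)$ and $R\ge\omega^{1/2}$.

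\begin{lem}\label{lem:decomp}
Let $q$ be a symbol at frequency $\omega$ and let $y\in\BB_{1/3}$.
\begin{enumerate}
\item For all $\rho\in I$,
$$ \varphi\,q(D)\delta_y=\omega^{d/4}\sum_{n\in\ZZ^d}v_n, $$
where $v_n$ is a packet centered at $z_n=(y,\omega^{-1/2}n)$. It vanishes unless $\rho\,\omega^{1/2}n$ lies within $O(\omega^{1/2})$ of $\supp q$.
\item If $\sigma(y,\cdot)^{1/2}$ stays at distance at least $R$ from $[\lambda/2,2\lambda]$ on $\supp q$, then
$$\|W\varphi\,q(D)\delta_y\|_2\le C_N\,\omega^d(\omega^{1/2}/R)^N.$$
\end{enumerate}
\end{lem}
\begin{proof}
Take $\theta\in C_c^\infty(\RR^d)$ with $\sum_n\theta(\cdot-n)=1$, and cut $q$ by the functions $\theta(\xi/(\rho\omega^{1/2})-n)$. The $n$-th piece is $\omega^{d/4}T_{z_n}b_n$, where
$$ b_n(w,\rho)=\frac{\rho^{3d/4}}{(2\pi)^d}\,\varphi(y+\hbar^{1/2}w)\int e^{i\rho^{1/2}\zeta\cdot w}\,q\big(\rho\omega^{1/2}(n+\zeta)\big)\theta(\zeta)\,d\zeta . $$
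These profiles are bounded, the derivatives in $\rho$ being controlled by the Euler derivatives of $q$. This proves (1). For (2), take $\rho=1$ and apply Lemma \ref{lem:spec} to each of the $O(\omega^{d/2})$ packets.
\end{proof}

The main estimate concerns the frequencies that are not too close to $\lambda^2$.

\begin{prop}\label{prop:osc}
Let $\lambda\lesssim\omega\le\lambda^{2-\delta}$ and $\mu=\omega/\lambda$. Let $q$ be a symbol at frequency $\omega$ which vanishes for $|\xi|\le\omega/4$. For all $y\in\RR^d$,
\begin{equation}\label{eq:osc}
\|W\varphi\,q(D)\delta_y\|_*\lesssim\lambda^\gamma\mu^{-(k-m)/2}.
\end{equation}
If moreover $q$ is supported within $O(\omega^{1/2})$ of a ray, then
\begin{equation}\label{eq:sector}
\|W\varphi\,q(D)\delta_y\|_*\lesssim\mu^{1/2}.
\end{equation}
\end{prop}
\begin{proof}
If $y\notin\BB_{1/3}$, then $\varphi\,q(D)\delta_y$ is negligible. So let $y\in\BB_{1/3}$, and set
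$$\ell=\lambda\omega^{-1/2}\ge\lambda^{\delta/2}.$$
Take $\psi\in C_c^\infty(]0,\infty[)$ equal to $1$ on $[1/16,16]$. By Lemma \ref{lem:decomp}(2), multiplying $q$ by $\psi(\sigma(y,\cdot)/\lambda^2)$ only produces a negligible error. After this is done, the packets of Lemma \ref{lem:decomp}(1) satisfy
$$ |n|\simeq\omega^{1/2},\qquad \ell_n:=\sigma(y,n)^{1/2}\simeq\ell,\qquad \sigma(z_n)^{1/2}\simeq1/\mu. $$

We insert this decomposition under the integral \eqref{eq:subord}, with the same value of $\rho$. The point of this choice is that
$$ e^{-iL/(\lambda\rho)}=e^{-i\mu P/\hbar}, $$
so that neither the centers nor the time depend on $\rho$. Apply Proposition \ref{prop:packet} with $\tau=\mu$ and $\eps=1/\mu$. Since $\hbar^{1/2}/\eps\simeq1/\ell$, the errors are negligible. We have $\mu\sigma(z_n)/\hbar=\rho\mu\ell_n^2$ and $\lambda=\mu\ell^2$. Therefore $W\varphi\,q(D)\delta_y=\sum_nk_n$ up to a negligible function, where, in a chart around the base point of $\Phi_\mu(z_n)=(y_n,\eta_n)$,
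$$ k_n(x)=\lambda^{1/2}\omega^{d/2}\int_Ia_\lambda(\rho)\,e^{i\rho(\beta_n+\omega^{1/2}\eta_n\cdot w)}\,b'_n(w,\rho)\,d\rho. $$
Here $w=\omega^{1/2}(x-y_n)$, the $b_n'$ are bounded in $C^\infty(I,\cS)$, $|\eta_n|\simeq1$, and
$$ \beta_n=\mu(\ell_n^2-\ell^2/4),\qquad |\beta_n|\simeq\omega^{1/2}|\ell_n-\ell/2|. $$

The phase is linear in $\rho$, and integration by parts gives
$$ |k_n(x)|\lesssim\lambda^{1/2}\omega^{d/2}\langle\beta_n+\omega^{1/2}\eta_n\cdot w\rangle^{-4}\langle w\rangle^{-d-3}. $$
Moreover $\langle\ell_n-\ell/2\rangle\lesssim\langle w\rangle\langle\beta_n+\omega^{1/2}\eta_n\cdot w\rangle$. We spend two powers of each bracket on this inequality and integrate the rest in $x$. The result is
\begin{equation}\label{eq:plate}
\|k_n\|_1\lesssim\mu^{-1/2}\langle\ell_n-\ell/2\rangle^{-2}.
\end{equation}

It remains to count the $n$ for which $\ell_n$ lies in a given interval $[a,a+1]$, with $a\simeq\ell$. Let $\mathcal V(a)$ be the volume in \eqref{eq:vol} for $S=C\omega^{1/2}$ and $R=a$. By scaling, $a^{-d}\mathcal V(a)$ is non increasing. The number of such $n$ is thus at most
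$$ \mathcal V(a+C)-\mathcal V(a-C)\lesssim\mathcal V(a)/a\lesssim\ell^{k-1}\omega^{m/2}. $$
Since $\ell=(\lambda/\mu)^{1/2}$ and $\omega=\lambda\mu$, we have $\mu^{-1/2}\ell^{k-1}\omega^{m/2}=\lambda^\gamma\mu^{-(k-m)/2}$. Summing \eqref{eq:plate} gives \eqref{eq:osc}.

If $q$ is supported near the ray of a unit vector $e$, then $n=se+O(1)$ with $s\simeq\omega^{1/2}$, and $\ell_n=s\,\sigma(y,e)^{1/2}+O(1)$. So $\sigma(y,e)^{1/2}\simeq1/\mu$, unless there is no packet at all. Each unit interval now contains $O(\mu)$ of the $\ell_n$, and \eqref{eq:sector} follows.
\end{proof}

\begin{rmk}
On the level set $\sigma^{1/2}=1/(2\mu)$, the map $\Phi_\mu$ is the time one flow of $\sqrt\sigma$. So \eqref{eq:plate} says that the kernel of $W$ is carried by the image of $T_y^*M\setminus E^\perp$ under this flow. This Lagrangian plays the role of $\Lambda_1$ in \cite{LV}.
\end{rmk}

We now fix a Littlewood--Paley decomposition
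$$ 1=q_{\mathrm{low}}(\xi)+\sum_\omega q_\omega(\xi),\qquad \omega=2^jc\lambda,\quad j\ge1, $$
with $q_{\mathrm{low}}$ supported in $|\xi|\le2c\lambda$ and $q_\omega$ supported in $\omega/2\le|\xi|\le2\omega$. The constant $c$ is chosen so that $\sigma^{1/2}\le\lambda/4$ on $\supp q_{\mathrm{low}}$. By Lemma \ref{lem:decomp}(2), $W\varphi\,q_{\mathrm{low}}(D)\delta_y$ is then negligible for $y\in\BB_{1/8}$.

\begin{prop}\label{prop:high}
For $y\in\BB_{1/8}$,
$$ \sum_{\omega>\lambda^{2-\delta}}\|W\varphi\,q_\omega(D)\delta_y\|_*\lesssim\lambda^{m/2+2d\delta}\log\lambda . $$
\end{prop}
\begin{proof}
By \eqref{eq:subell} and duality, $\|W\varphi\,q_\omega(D)\delta_y\|_2\le C_N\lambda^{2N}\omega^{d/2-N}$. Hence the terms with $\omega>\lambda^{2+\delta}$ have a negligible sum.

There remain $O(\log\lambda)$ terms, with $\lambda^{2-\delta}<\omega\le\lambda^{2+\delta}$. For these we set $R=\lambda^{1+\delta}$, $\hbar=1/\omega$ and $\eps=R/\omega$, so that
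$$ \hbar^{1/2}/\eps=\omega^{1/2}/R\le\lambda^{-\delta/2},\qquad \eps\le\lambda^{-1+2\delta}. $$
Let $\psi\in C_c^\infty(]-1,1/2[)$ be equal to $1$ on $[0,1/4]$. By Lemma \ref{lem:decomp}(2), we may replace $q_\omega$ by $q=q_\omega\,\psi(\sigma(y,\cdot)/R^2)$. The function $f=\varphi\,q(D)\delta_y$ satisfies $\|f\|_2^2\lesssim R^k\omega^m$ by \eqref{eq:vol}. By Lemma \ref{lem:decomp}(1), with the parameter of the packets frozen at $1$, it is $\omega^{d/4}$ times a sum of $O(\omega^{d/2})$ packets whose centers satisfy $\sigma\le\eps^2$.

The operators in \eqref{eq:subord} are of the form $e^{-i\tau P/\hbar}$ with $0\le\tau\le2\omega/\lambda=2\lambda^\delta/\eps$. Corollary \ref{cor:slow}, with $K=\lceil2\lambda^\delta\rceil$, shows that $Wf$ is negligible outside a Euclidean ball of radius $C\lambda^{-1+3\delta}$. By the Cauchy--Schwarz inequality,
$$ \|Wf\|_*\lesssim\big(\lambda^{(-1+3\delta)d}R^k\omega^m\big)^{1/2}+\lambda^{-N}\lesssim\lambda^{m/2+2d\delta}. \qedhere $$
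\end{proof}

The second assertion of the next theorem is what will allow us to sum over $\lambda$ without any loss.

\begin{thm}\label{thm:L1}
For all $\lambda\ge1$ and $f\in L^1(M)$,
\begin{equation}\label{eq:L1}
\|Wf\|_*\lesssim\lambda^\gamma\|f\|_1 .
\end{equation}
If $f$ is supported in a ball $B$ of radius $r$, with $1/\lambda\le r\le r_0$, then
\begin{equation}\label{eq:L1ball}
\|Wf\|_*\lesssim\lambda^\gamma(\lambda r)^{-\frac1{4(d+1)}}|B|^{1/2}\|f\|_2 .
\end{equation}
\end{thm}
\begin{proof}
For bounded $\lambda$, both estimates follow from the boundedness of $W:L^1\to L^2$. So let $\lambda$ be large, and take $\delta=1/(10d)$. By \eqref{eq:mk}, the bound \eqref{eq:osc} is $O(\lambda^\gamma\mu^{-1/2})$. Also $m/2\le\gamma-1/2$, so the bound in Proposition \ref{prop:high} is $O(\lambda^{\gamma-1/4})$. Summing over $\omega$ in the chart centered at $y$, we get $\|W\delta_y\|_*\lesssim\lambda^\gamma$. This is \eqref{eq:L1}.

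For \eqref{eq:L1ball} we use the chart centered at the center of $B$, so that $f=\varphi f$. Since $\|f\|_1\le|B|^{1/2}\|f\|_2$ and $r\le1$, the contributions of $q_{\mathrm{low}}$ and of the $\omega>\lambda^{2-\delta}$ satisfy the required bound. For the other frequencies, we claim that
\begin{equation}\label{eq:claim}
\|W\varphi\,q_\omega(D)f\|_*\lesssim\lambda^\gamma\min\big(\mu^{-1/2},\ \mu^{d/2}(\lambda r)^{-1/4}\big)|B|^{1/2}\|f\|_2 .
\end{equation}
Summation over the dyadic values of $\mu$ then gives \eqref{eq:L1ball}. The first bound in \eqref{eq:claim} follows from \eqref{eq:osc}, so only the second one has to be proved.

As in \cite{SSS}, write $q_\omega=\sum_eq_e$ by means of a partition of unity homogeneous of degree $0$. Here $e$ runs over $O(\omega^\gamma)$ unit vectors. The $q_e$ are supported in boundedly overlapping sectors of aperture $\simeq\omega^{-1/2}$, and
\begin{equation}\label{eq:sss}
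|\partial_e^j\partial_\perp^\alpha q_e|\lesssim\omega^{-j-|\alpha|/2},
\end{equation}
where $\partial_\perp$ denotes derivatives orthogonal to $e$. Apply \eqref{eq:sector} to a symbol of the same kind which equals $1$ on $\supp q_e$. We obtain
\begin{equation}\label{eq:sumsectors}
\|W\varphi\,q_\omega(D)f\|_*\lesssim\mu^{1/2}\sum_e\|q_e(D)f\|_{L^1(\RR^d)} .
\end{equation}

Choose $\vartheta\in C_c^\infty(\RR^d)$ such that $\hat\vartheta$ has no zero in $|\xi|\le4$. Set $\vartheta_\omega=\omega^d\vartheta(\omega\,\cdot)$ and $f_\omega=\vartheta_\omega*f$. Then $q_e(D)f=q'_e(D)f_\omega$, where $q'_e=q_e/\hat\vartheta(\cdot/\omega)$ still satisfies \eqref{eq:sss}. Since $\omega r\gtrsim1$, the function $f_\omega$ is supported in $|x|\lesssim r$. By \eqref{eq:box}, we have $|\vartheta_\omega|*\mathbf 1_B\lesssim\min(1,\omega r^2)^m$, and the Cauchy--Schwarz inequality gives
$$ \|f_\omega\|_2^2\lesssim\min(1,\omega r^2)^m\|f\|_2^2 . $$

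Let $r'=\max(r,\omega^{-1/2})$, and consider the polynomial weights
$$ \Theta_e(x)=\big(1+r^{-2}(x\cdot e)^2+r'^{-2}|x_\perp|^2\big)^d. $$
By the Leibniz rule and \eqref{eq:sss}, $\Theta_e\,q'_e(D)f_\omega$ is a sum over $|\alpha|\le2d$ of terms $q_{e,\alpha}(D)[(x/r)^\alpha f_\omega]$, where $q_{e,\alpha}$ is bounded and supported in $\supp q_e$. By Plancherel's formula and the bounded overlap,
$$\sum_e\|\Theta_e\,q'_e(D)f_\omega\|_2^2\lesssim\|f_\omega\|_2^2.$$
Since $\|\Theta_e^{-1}\|_2^2\simeq r\,r'^{d-1}$, it follows that
$$ \Big(\sum_e\|q_e(D)f\|_1\Big)^2\lesssim r\max(1,\omega r^2)^\gamma\min(1,\omega r^2)^m\|f\|_2^2 . $$

Divide the right hand side by $\omega^{2\gamma}r^Q\|f\|_2^2$. If $\omega r^2\le1$, the quotient is $(\omega r)^{1-k}$. If $\omega r^2\ge1$, it is $\omega^{-\gamma}r^{-m}\le\omega^{(1-k)/2}$. In both cases it is $O((\omega r)^{-1/2})$, because $k\ge2$. Together with \eqref{eq:sumsectors} and $|B|\simeq r^Q$, this proves the second bound in \eqref{eq:claim}.
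\end{proof}

\section{Summation of the frequencies and $L^p$ estimates}\label{sec:sum}

\begin{thm}\label{thm:Lp}
Let $1<p<\infty$. Let $F$ be a smooth even function with $\supp\hat F\subset[-2,2]$. Assume that $F(\zeta)=a_+(\zeta)e^{i\zeta}+a_-(\zeta)e^{-i\zeta}$ for $\zeta\ge1$, where $|a_\pm^{(j)}(\zeta)|\le C_j\zeta^{-s_p-j}$. Then $F(\sqrt L)$ is bounded on $L^p(M)$.
\end{thm}
\begin{proof}
By duality we may assume $1<p<2$. The manifold is covered by balls $B(o,1)$ such that the balls $B(o,3)$ have bounded overlap. By (c), it is enough to consider $f\in L^2$ supported in one ball $B(o,1)$, and to estimate $F(\sqrt L)f$ in $L^p(B(o,3))$. Let $\Omega=B(o,4)$.

Fix an even function $\phi\in\cS(\RR)$ with $\supp\hat\phi\subset[-1,1]$ and $\phi(0)=0$, and without zeros in $[1/2,2]$. Write $\phi_\lambda=\phi(\sqrt L/\lambda)$. A dyadic partition of unity gives
$$ F(\sqrt L)=F_0(\sqrt L)+\sum_\pm\sum_{\lambda=2,4,\dots}\lambda^{-s_p}\phi_\lambda W^\pm_\lambda, $$
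where $F_0$ is bounded with compact support, and $W_\lambda^\pm=\chi^\pm_\lambda(\sqrt L/\lambda)e^{\pm i\sqrt L}$ for a bounded family $\chi_\lambda^\pm$ supported in $[1/2,2]$. The first term maps $L^1$ into $L^2$ by \eqref{eq:subell}, so it is harmless. We fix the sign and drop it from the notation.

On $B(o,3)$ we have $\phi_\lambda W_\lambda f=\phi_\lambda(\mathbf 1_\Omega W_\lambda f)$. Moreover
$$ \Big\|\sum_\lambda\phi_\lambda g_\lambda\Big\|_p\lesssim\Big(\sum_\lambda\|g_\lambda\|_p^p\Big)^{1/p}. $$
This holds for $p=1$ by Lemma \ref{lem:cgt}, for $p=2$ by the spectral theorem, and in between by interpolation. Since $ps_p=(2-p)\gamma$, it now suffices to prove that
\begin{equation}\label{eq:besov}
\sum_\lambda\lambda^{(p-2)\gamma}\|W_\lambda f\|_{L^p(\Omega)}^p\lesssim\|f\|_p^p .
\end{equation}

Let $Y=\{2,4,\dots\}\times\Omega$, where the sheet of index $\lambda$ carries $\lambda^{-2\gamma}$ times the measure of $M$. The total mass of $Y$ is bounded. Estimate \eqref{eq:besov} says that the operator
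$$\cT f(\lambda,x)=\lambda^\gamma W_\lambda f(x)$$
maps $L^p(B(o,1))$ into $L^p(Y)$. It is bounded on $L^2$ by the spectral theorem. By the Marcinkiewicz theorem, it is enough to show that it has weak type $(p_0,p_0)$ for some $1<p_0<p$.

Let $b$ have integral zero and be supported in a ball $B$ of radius $r\le r_0$. If $\lambda r\le1$, we factor $\phi_\lambda$ out of $W_\lambda$ on the right, and use \eqref{eq:L1} and Lemma \ref{lem:cgt}(2). If $\lambda r\ge1$, we interpolate between \eqref{eq:L1} and \eqref{eq:L1ball}. For some $c>0$, this gives
$$ \lambda^{-\gamma}\|W_\lambda b\|_{L^1(\Omega)}\lesssim\min\big(\lambda r,(\lambda r)^{-c}\big)|B|^{1-1/p_0}\|b\|_{p_0}. $$
Summing over $\lambda$, we obtain
\begin{equation}\label{eq:atom}
\|\cT b\|_{L^1(Y)}\lesssim|B|^{1-1/p_0}\|b\|_{p_0}.
\end{equation}

Now let $\alpha>0$, and let $C_0$ be a large constant. If $\alpha\le C_0\|f\|_{p_0}$, the weak type inequality at height $\alpha$ holds because $Y$ has bounded mass. Otherwise, we use the Calder\'on--Zygmund decomposition in the space of homogeneous type $B(o,1)$ \cite{CW}. It gives $f=f_0+\sum b_i$, where $b_i$ has integral zero and is supported in a ball $B_i$, and
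$$ \|f_0\|_2^2\lesssim\alpha^{2-p_0}\|f\|_{p_0}^{p_0},\qquad \|b_i\|_{p_0}\lesssim\alpha|B_i|^{1/p_0},\qquad \sum_i|B_i|\lesssim\alpha^{-p_0}\|f\|_{p_0}^{p_0}. $$
The last inequality forces the radii to be at most $r_0$ if $C_0$ is large. By \eqref{eq:atom}, the measure of $\{|\cT f|>2\alpha\}$ is at most
$$ \alpha^{-2}\|\cT f_0\|_2^2+\alpha^{-1}\sum_i\|\cT b_i\|_1\lesssim\alpha^{-p_0}\|f\|_{p_0}^{p_0}.\qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
By Lemma \ref{lem:rescale} we may assume $t=1$. The case $p=2$ is clear. Otherwise, both multipliers have the form $\Gamma(\zeta)(1+\zeta^2)^{-a}$ with $a>0$. Here $\Gamma(\zeta)$ is $\cos\zeta$ or $(1+\zeta^2)\zeta^{-1}\sin\zeta$, so that $\supp\hat\Gamma\subset[-1,1]$. With a suitable constant $c_a$, we have
$$ (1+\zeta^2)^{-a}=G(\zeta)+c_a\,e^{-\zeta^2}\int_1^\infty u^{a-1}e^{-u}e^{-(u-1)\zeta^2}du, $$
where
$$ G(\zeta)=c_a\int_0^1u^{a-1}e^{-u(1+\zeta^2)}du. $$
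The function $G$ is a symbol of order $-2a$. Away from the origin, $\hat G$ and its derivatives have Gaussian decay. Write $G=G_0+G_1$, where $\hat G_0$ is the product of $\hat G$ with an even cutoff supported in $[-1,1]$ and equal to $1$ near $0$.

Theorem \ref{thm:Lp} applies to $\Gamma G_0$. The Fourier transforms of $\Gamma G_1$ and $\Gamma e^{-\zeta^2}$ have Gaussian decay, together with their derivatives. By Lemma \ref{lem:cgt}(1) and the bound $|B(y,R)|\le Ce^{CR}$, the corresponding operators are bounded on $L^1$. By duality and interpolation they are bounded on $L^p$. Finally, $e^{-(u-1)L}$ is a contraction of $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:half}]
The balls of $M_t$ now satisfy $|B(y,R)|\lesssim R^Q$ for all $R$. On a M\'etivier group, $M_t$ is isomorphic to $M$ for every $t>0$. By Lemma \ref{lem:cgt}(1), applied on $M_t$, the operator $F(t\sqrt L)$ is therefore bounded on $L^1$ when $F\in\cS(\RR)$ is even. The bound is uniform in $t>0$ and on bounded sets of $F$. For $t\ge1$ on a closed manifold, this follows instead from \eqref{eq:subell} and the finiteness of the volume.

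We work on $M_t$, and we may assume that $\supp\chi\subset[1/2,2]$. Outside $[-3/2,3/2]$, the Fourier transform of $\chi(|\zeta|/\lambda)e^{\pm i|\zeta|}$ and its derivatives decrease rapidly, uniformly in $\lambda$. So this multiplier is the sum of a function bounded in $\cS(\RR)$ and a function $F$ with $\supp\hat F\subset[-2,2]$. The function $F(\sqrt L)\delta_y$ is supported in $B(y,2)$, so its $L^1$ norm is controlled by its norm $\|\cdot\|_*$. The $L^1$ estimate now follows from \eqref{eq:L1}.

In the same way, the part of $(1+\zeta^2)^{-s_p/2}e^{\pm i|\zeta|}$ living away from $0$ is the sum of a Schwartz function and a function covered by Theorem \ref{thm:Lp}. The part near $0$ can be written $\psi(\zeta)+\sum_{j\ge0}2^{-j}\psi_j(2^j\zeta)$, where $\psi$ and the $\psi_j$ are even and bounded in $\cS(\RR)$. It is thus bounded on $L^1$, and hence on $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:grushin}]
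Replacing $X_j$ by $tX_j$, we may assume $t=\pm1$. Consider first a closed manifold. Conditions (B1) and (B3) hold by compactness, and so do (b) and (c). Let $k$ now denote the minimum of the dimension of the span $E_y$ of the $X_j(y)$, and let $m=d-k$. Then \eqref{eq:vol} holds. The proofs of Propositions \ref{prop:osc} and \ref{prop:high}, and of the results they rely on, use (B2) only through \eqref{eq:vol}. They therefore remain valid.

We check that $m\le k$. Let $y$ be a point where $\dim E_y=k$. If the $X_j(y)$ are independent, the argument for \eqref{eq:mk} applies. Otherwise, let $X$ be a non trivial constant combination of the $X_j$ which vanishes at $y$. The map $Y\mapsto[X,Y](y)$, from constant combinations to $T_yM/E_y$, is onto because $J$ is invertible on $E_y^\perp\setminus0$. It kills the combinations that vanish at $y$. Hence $m\le k$, and in particular $m/2\le\gamma$.

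The two propositions thus give $\|W\delta_y\|_*\lesssim\lambda^{\gamma+2d\delta}\log(2\lambda)$, with $\delta$ arbitrarily small. This is an $L^1$ bound, since the volume is finite. Interpolation with $L^2$, duality and summation over dyadic $\lambda$ conclude the proof in this case.

For the Grushin operator, use the charts $(x-x_0,(u-u_0)/\langle x_0\rangle)$. They satisfy (B1), (B3) and \eqref{eq:vol} with $k=m=1$, except that the density is the constant $\langle x_0\rangle$. Given $y=(x_0,u_0)$, divide the measure by this constant, which does not change $L^1$ operator norms. The estimate of $W\delta_y$ only involves charts at a bounded distance from $y$, in which the density is now $\simeq1$. Also $|B(y,R)|\lesssim\langle R\rangle^3$. Since $L$ is homogeneous, the passage from $\|\cdot\|_*$ to $\|\cdot\|_1$ and the treatment of the low frequencies are the same as in the proof of Theorem \ref{intro:half}.
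\end{proof}

We end with the examples announced in the introduction.
\begin{enumerate}
\item A closed contact manifold, with any metric on its contact distribution and any density, has bounded geometry. So does each of its coverings. This includes the sub-Laplacians of closed strictly pseudoconvex CR manifolds, and in particular those of the odd dimensional spheres.
\item The same holds for closed fat manifolds of any corank, for instance quaternionic contact and $3$-Sasakian manifolds.
\item On a Lie group with a left invariant fat structure, one uses the translates of a single chart. For M\'etivier groups we obtain the endpoint left open in \cite{MM}, and for groups of Heisenberg type we recover the $L^p$ estimate of \cite{MSe}. Theorem \ref{intro:main} also applies to groups of exponential growth such as $SL_2(\RR)$.
\item Let $G$ be a Hausdorff Lie groupoid with compact base. Let $E\subset AG$ be a subbundle with a metric, which is fat for the bracket of the Lie algebroid, and fix a positive density on $AG$. These data define a right invariant sub-Laplacian $L=(L_x)$ on the source fibers $G_x$. The right translates of a compact family of charts centered at the units satisfy (B1)--(B3), the transition maps being controlled as in Lemma \ref{lem:rescale}. Hence Theorem \ref{intro:main} holds for $L_x$ on $L^p(G_x)$, uniformly in $x$.
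\end{enumerate}

\end{document}
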